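\documentclass[10pt]{amsart}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage{amssymb}

\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\numberwithin{equation}{section}

\newcommand{\1}{\mathbf{1}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\D}{\mathcal{E}}
\newcommand{\var}{\operatorname{Var}}
\newcommand{\Tb}{\overline{\mathcal{T}}}

\begin{document}

\title[Weak transport on random regular graphs]{Weak transport inequalities for random regular graphs and the spectral gap of the switch chain}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the uniform measure on $d$-regular graphs with $n$ vertices satisfies a weak transport-entropy inequality with a quadratic-linear cost, and an Efron--Stein inequality, with constants independent of both $n$ and $d$. In particular, convex Lipschitz functions of the adjacency matrix have bounded variance and exponential tails. The proof rests on an optimal spectral gap estimate, which also shows that the relaxation time of the switch chain is of order $nd$ for all $1\le d\le (n-1)/2$.
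\end{abstract}

\maketitle

\section{Introduction}

Talagrand showed in \cite{Tal95} that convex Lipschitz functions of independent bounded variables concentrate at a scale that does not depend on the number of variables. Marton \cite{Mar96} derived this from a transport inequality whose cost involves conditional probabilities of disagreement. Gozlan, Roberto, Samson and Tetali \cite{GRST} developed the duality theory of these \emph{weak} costs. They proposed them as the discrete substitute for the Wasserstein distance in the passage from curvature to dimension-free concentration.

Beyond product measures, such inequalities are known for mixing sequences \cite{Sam00}, permutations \cite{Tal95,Sam17} and some negatively dependent variables \cite{AP23}; see also \cite{Erc26} for functional inequalities on matroids. This paper treats a basic model with many interlocking hard constraints, the random regular graph. Such a graph is a binomial random graph conditioned on $n$ linear equations. The conditioning event is exponentially unlikely, so product inequalities give no information on deviations of order one.

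Let $\G$ be the set of simple $d$-regular graphs on $V=\{1,\dots,n\}$, assumed non-empty, with $n\ge2$. We view $\G$ as a subset of $\{0,1\}^E\subset\R^E$, where $E=\binom V2$, and write $\mu$ for the uniform measure on $\G$. The Euclidean norm is $|\cdot|$ and $H$ denotes relative entropy. The letters $c,C,C_0,\dots$ denote positive universal constants.

\begin{thm}\label{thm:transport}
For all $n,d$ and all probability measures $\nu_1,\nu_2$ on $\G$, there is a coupling $(X,Y)$, with $X\sim\nu_2$ and $Y\sim\nu_1$, such that
\[
c\,\E\min(\rho^2,\rho)\le H(\nu_1|\mu)+H(\nu_2|\mu),\qquad\text{where}\quad \rho^2=\sum_{ij\in E}\P(X_{ij}\ne Y_{ij}\,|\,X)^2 .
\]
\end{thm}

Say that $\xi:\G\to\R^E$ is a \emph{slope} of $f:\G\to\R$ if
\[
f(x)-f(y)\le\sum_{ij\in E}|\xi_{ij}(x)|\,\1_{x_{ij}\ne y_{ij}},\qquad x,y\in\G .
\]
For instance, any choice of subgradients of a convex function is a slope.

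\begin{thm}\label{thm:ES}
Set $p=d/(n-1)$. If $\xi$ is a slope of $f$, then
\[
\var_\mu f\le C\int\Big((1-p)\sum_{ij:\,x_{ij}=1}\xi_{ij}(x)^2+p\sum_{ij:\,x_{ij}=0}\xi_{ij}(x)^2\Big)\,\mu(dx).
\]
If $|\xi|\le1$ on $\G$, then also $\mu(|f-\E f|\ge t)\le Ce^{-ct}$ for all $t\ge0$.
\end{thm}

Up to the constant, the first bound is the one given by the Efron--Stein inequality for independent edges of density $p$. It applies, for example, to the second eigenvalue of the adjacency matrix, whose variance is therefore bounded uniformly in $n$ and $d$.

Both theorems come from a spectral gap estimate, which has a further consequence. A \emph{switch} replaces two disjoint edges $uy,vz$ by two non-edges $uz,vy$; we write $x\sim x'$ if $x'$ is obtained from $x$ by a switch. The \emph{switch chain} picks a uniform pair of disjoint edges and replaces it by a uniform perfect matching of its four endpoints, provided the result is simple.

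\begin{thm}\label{thm:switch}
For $n\ge4$, $1\le d\le(n-1)/2$ and all $f:\G\to\R$,
\begin{equation}\label{eq:switch}
\var_\mu f\le\frac C{nd}\int\sum_{x'\sim x}(f(x)-f(x'))^2\,\mu(dx).
\end{equation}
The relaxation time of the switch chain lies between $c\,nd$ and $C\,nd$. Its mixing time is at most $C(nd)^2\log n$.
\end{thm}

Let us compare with earlier work. Concentration for regular graphs is classically obtained from the configuration model when the degree is small \cite{Wor99}, and for linear statistics from size-biased couplings \cite{CGJ18}. Kannan, Tetali and Vempala \cite{KTV99} proved polynomial mixing of the switch chain on regular bipartite graphs. Cooper, Dyer and Greenhill \cite{CDG07} did so for regular graphs, with a bound of order $d^{23}n^8$ up to a logarithm. Tikhomirov and Youssef \cite{TY23} found the order $nd$ of the relaxation time for \emph{bipartite} regular graphs with $3\le d\le n^{c}$. To our knowledge, the sharp order was not known for general regular graphs.

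Our argument uses Caputo's reduction to three particles \cite{Cap08} and the correlation operator of Carlen, Carvalho and Loss \cite{CCL03}. Fu, Qin and Wang \cite{FQW26} recently applied a three-row reduction and a harmonic decomposition to binary matrices with arbitrary margins. They obtain a gap of order one for the dynamics that resamples each pair of rows at unit rate. Dimension-free concentration requires a gap of order $n$. This calls for a \emph{strict} three-row inequality, which turns out to fail in one exceptional case. For graphs one must also handle the fact that updates at disjoint pairs of vertices do not commute. The passage from variance to transport follows Bobkov and Ledoux \cite{BL97} and Adamczak and Strzelecki \cite{AS19}.

We stress one limitation. Theorem \ref{thm:transport} has the cost $\min(\rho^2,\rho)$, and so gives exponential tails. We do not prove Marton's inequality with the cost $\rho^2$, which would give Gaussian tails, nor the expected mixing time $nd\log n$.

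The paper is organized as follows. Section 2 introduces the trade dynamics and states the gap estimate. Section 3 solves the three-row problem. Section 4 proves the gap estimate. Section 5 contains the proofs of Theorems \ref{thm:transport} and \ref{thm:ES} and a concentration corollary. Section 6 is devoted to the switch chain.

\section{The trade dynamics}

\subsection{Notations}
Expectations, and the scalar product and norm of $L^2$, refer to $\mu$ unless stated otherwise. We write $N(u)$ for the neighbourhood of $u$, and $N[u]=N(u)\cup\{u\}$.

For a pair $e=\{u,v\}$, let $\Delta_e(x)$ be the set of vertices outside $e$ that are adjacent to exactly one of $u,v$. Since $u$ and $v$ have the same degree, exactly half of these vertices are adjacent to $u$. We write $|\Delta_e|=2h_e$. Note that
\begin{equation}\label{eq:codeg}
|N(u)\cap N(v)|=d-x_{uv}-h_e .
\end{equation}

Let $\F_e$ be the $\sigma$-field generated by $x_{uv}$, the entries $x_{ij}$ with $i,j\notin e$, and the sums $x_{uw}+x_{vw}$ with $w\notin e$. Given $\F_e$, the set $N(u)\cap\Delta_e$ is a uniform $h_e$-subset of $\Delta_e$. Resampling it is called a \emph{trade}; this is the move of the Curveball algorithm \cite{CBS18}. Set
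\[
P_e=\E[\,\cdot\,|\F_e],\qquad L_e=I-P_e,\qquad L=\sum_eL_e,\qquad \D(f)=\langle f,Lf\rangle=\sum_e\|L_ef\|^2 .
\]
Any two elements of $\G$ are joined by a sequence of switches \cite{Tay81}, and every switch is a possible outcome of a trade. Hence the kernel of $L$ consists of the constants.

\subsection{The gap estimate}
\begin{thm}\label{thm:gap}
For all $n,d$ and all $f:\G\to\R$, one has $\var f\le \frac{C_0}n\,\D(f)$. One can take $C_0=24$ if $n\ge104$.
\end{thm}

\section{The three-row problem}

Consider the uniform measure on the $0$--$1$ matrices with three rows, prescribed column sums, and three \emph{equal} prescribed row sums. Let $A$ be the set of columns with sum $1$ and $B$ the set of columns with sum $2$, and put $a=|A|$, $b=|B|$. The other columns are constant. We call the system \emph{exceptional} if $a=b=2$.

Let $P^{(i)}$ be the conditional expectation given row $i$, and set $\Lambda=\sum_{i=1}^3(I-P^{(i)})$.

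\begin{lem}\label{lem:three}
One always has $\Lambda^2-\Lambda\succeq0$. If the system is not exceptional, then $\Lambda^2-\Lambda\succeq\frac16\Lambda$.
\end{lem}

The proof uses the following elementary fact.

\begin{lem}\label{lem:lip}
Let $Q$ be a Markov kernel on a finite interval $J\subset\mathbb Z$. Assume that, whenever $s,s+1\in J$, the law $Q(s,\cdot)$ stochastically dominates $Q(s+1,\cdot)$ and their means differ by at most $2/3$. Then every eigenvalue $\lambda$ of $Q$ with a non-constant eigenfunction satisfies $|\lambda|\le2/3$.
\end{lem}

\begin{proof}
A monotone coupling gives $\mathrm{Lip}(Q\phi)\le\frac23\mathrm{Lip}(\phi)$ for all $\phi$.
\end{proof}

To check the domination we shall use likelihood ratios: a law $q^+$ dominates a law $q\ll q^+$ as soon as $q/q^+$ is non-increasing on the support of $q^+$.

\begin{proof}[Proof of Lemma \ref{lem:three}]
\emph{Step 1: the correlation operator.}
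Encode a row by the pair $U=(S,R)$, where $S\subset A$ is the set of its ones in $A$, and $R\subset B$ is the set of its zeros in $B$. The three sets $S_i$ partition $A$ and the three sets $R_i$ partition $B$. Equality of the row sums means that
\[
|S_i|-|R_i|=\delta:=(a-b)/3,\qquad i=1,2,3 .
\]
The rows are exchangeable. So the operator defined by $Kg(U_1)=\E[g(U_2)|U_1]$ is self-adjoint.

On mean-zero functions, $\sum_iP^{(i)}$ has the same non-zero eigenvalues as the $3\times3$ block matrix with $I$ on the diagonal and $K$ off the diagonal. The eigenvalues of this matrix are $1+2\kappa$ and $1-\kappa$, where $\kappa$ runs over the eigenvalues of $K$ on mean-zero functions. We shall prove that
\begin{equation}\label{eq:kappa}
-\tfrac12\le\kappa\le\tfrac1{\sqrt6}\quad\text{in the non-exceptional case},\qquad |\kappa|\le\tfrac12\quad\text{in all cases}.
\end{equation}
The eigenvalues of $\Lambda$ on mean-zero functions are then at least $2-2/\sqrt6>7/6$ in the non-exceptional case, and at least $1$ in all cases. The lemma follows.

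Given $U_1=(S,R)$, put $s=|S|$ and
\[
\alpha=|A\setminus S|=a-s,\qquad\beta=|B\setminus R|=\alpha-2\delta,\qquad h=(\alpha+\beta)/2 .
\]
Let $W$ be the set of columns of $(A\setminus S)\cup(B\setminus R)$ in which the second row has a one. It is a uniform $h$-subset of these $2h$ columns, and $U_2=(S',R')$ is given by $S'=W\cap A$ and $R'=(B\setminus R)\setminus W$. Decreasing $s$ by one increases each of $\alpha,\beta,h$ by one.

\emph{Step 2: reduction to one variable.}
The operator $K$ commutes with the permutations of $A$ and of $B$. Fix $\kappa$. Choose a non-zero mean-zero eigenfunction $g$ that is antisymmetric under a maximal number of disjoint transpositions, say $k$ inside $A$ and $l$ inside $B$. Then $g$ is invariant under every further disjoint transposition $\tau$ inside $A$ or $B$, since otherwise $g-g\circ\tau$ would contradict maximality. Therefore
\[
g(S,R)=\chi(S,R)\,\phi(|S|),
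\]
where $\chi$ is the product of the $k$ factors $\1_S(i)-\1_S(i')$ and the $l$ factors $\1_R(i)-\1_R(i')$ attached to the transpositions $(i\,i')$. The function $\phi$ is defined on the interval
\[
J=\{s:\ k\le s\le a-k,\ l\le s-\delta\le b-l\}.
\]

Suppose $\chi(S,R)\ne0$. Exactly one element of each transposed pair lies outside $S\cup R$. Let $\mathcal A$ be the event that these $k+l$ elements all belong to $S'\cup R'$. Then $\chi(S',R')=(-1)^{k+l}\chi(S,R)\1_{\mathcal A}$, so that
\begin{equation}\label{eq:sector}
\kappa\,\phi(s)=(-1)^{k+l}\,\E\big[\phi(|S'|)\1_{\mathcal A}\ \big|\ U_1=(S,R)\big].
\end{equation}
The event $\mathcal A$ says that $k$ given columns lie in $W$ and $l$ other given columns do not.

\emph{Step 3: the case $k+l\ge2$.}
Two given columns both lie in $W$, or both lie outside $W$, with probability $\frac{h-1}{2(2h-1)}\le\frac14$ each. The first lies in $W$ and the second does not with probability $\frac{h}{2(2h-1)}$. Hence $\P(\mathcal A)\le1/3$, except when $h=k=l=1$, in which case $\P(\mathcal A)=1/2$. In particular $|\kappa|\le1/2$.

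If $h=k=l=1$, then $\alpha=\beta=1$, so $a=b\ge2$. On $\mathcal A$ we then have $|S'|=1$, and the new value of $h$ is $a-1$. This is at least $2$ unless the system is exceptional. Iterating \eqref{eq:sector} twice from a maximum point of $|\phi|$ gives $\kappa^2\le\frac12\cdot\frac13$ in the non-exceptional case.

\emph{Step 4: the case $k+l=1$.}
By the symmetry between $A$ and $B$, assume $k=1$ and $l=0$. Then $h\ge1$ and $\P(\mathcal A)=1/2$. So \eqref{eq:sector} reads $-2\kappa\phi=Q\phi$, where $Q$ is the Markov kernel on $J$ given by
\[
Q(s,j)\propto\binom{\alpha-1}{j-1}\binom{\beta}{h-j},\qquad\text{with mean}\quad1+\frac{(\alpha-1)(h-1)}{2h-1}.
\]
If $\phi$ is constant, then $\kappa=-1/2$. Otherwise, note that $Q(s,j)/Q(s-1,j)$ is proportional to $(\alpha+1-j)(h+1-j)$, which is non-increasing on the support of $Q(s-1,\cdot)$. Since $\alpha\le2h$, the difference of the means is
\[
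\frac{\alpha h}{2h+1}-\frac{(\alpha-1)(h-1)}{2h-1}=\frac{2h^2-h-1+\alpha}{4h^2-1}\le\frac{h+1}{2h+1}\le\frac23 .
\]
Lemma \ref{lem:lip} gives $|\kappa|\le1/3$.

\emph{Step 5: the case $k=l=0$.}
Here $\phi$ is not constant and $\kappa\phi(s)=\sum_jq_h(j)\phi(j)$, where
\[
q_h(j)=\binom\alpha j\binom\beta{h-j}\Big/\binom{2h}h .
\]
We couple $q_h$ and $q_{h+1}$. Add a new column $u$ of type $A$ and a new column $v$ of type $B$, and transform $W$ as follows:
\begin{itemize}
\item with probability $\frac{h+1}{2(2h+1)}$ each, add $u$, or add $v$;
\item with probability $\frac{h}{2(2h+1)}$, add both $u$ and $v$ and remove a uniform element of $W$;
\item with probability $\frac{h}{2(2h+1)}$, add a uniform old column not in $W$.
\end{itemize}
The result is a uniform $(h+1)$-subset of the $2h+2$ columns. If $|W\cap A|=j$, this number increases by one with probability $\frac{(h+1)+(h-j)+(\alpha-j)}{2(2h+1)}$, and is otherwise unchanged. Writing $D\phi(j)=\phi(j+1)-\phi(j)$, we obtain, for $s-1,s\in J$,
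\[
-2\kappa\,D\phi(s-1)=\sum_j\tilde q_h(j)D\phi(j),\qquad\tilde q_h(j)=q_h(j)\,\frac{2h+1+\alpha-2j}{2h+1}.
\]
The law $q_h$ has mean $\alpha/2$ and variance $\frac{\alpha\beta}{4(2h-1)}$. So $\tilde q_h$ is a probability measure on $\{j:\ j,j+1\in J\}$, with mean
\[
\frac\alpha2-\frac12\cdot\frac{\alpha\beta}{4h^2-1}.
\]
Since $\alpha\beta\le h^2$, the last fraction lies in $[0,1/3]$. Hence the means of $\tilde q_{h+1}$ and $\tilde q_h$ differ by at most $\frac12+\frac16=\frac23$. Moreover
\[
\frac{\tilde q_h(j)}{\tilde q_{h+1}(j)}\propto(\alpha+1-j)(h+1-j)\,\frac{2h+1+\alpha-2j}{2h+4+\alpha-2j}
\]
is non-increasing on the support of $\tilde q_{h+1}$. If $D\phi$ is constant, then $\kappa=-1/2$. Otherwise Lemma \ref{lem:lip} gives $|\kappa|\le1/3$. This proves \eqref{eq:kappa}.
\end{proof}

The exception is genuine: when $a=b=2$, the function $\chi$ with $k=l=1$ has eigenvalue $\kappa=1/2$.

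\section{Proof of the gap estimate}

Passing to complements preserves the trade dynamics, so we may assume $1\le d\le(n-1)/2$. Expanding the square gives
\begin{equation}\label{eq:expand}
\|Lf\|^2=\D(f)+\Sigma_1+\Sigma_0,\qquad\Sigma_r=\sum_{(e,e'):\,|e\cap e'|=r}\langle L_ef,L_{e'}f\rangle,
\end{equation}
where the sums run over ordered pairs.

\subsection{Overlapping pairs}
\begin{lem}\label{lem:overlap}
$\Sigma_1\ge\frac16\left(\frac n2-20\right)\D(f)$.
\end{lem}

\begin{proof}
Fix a triple of vertices $T=\{1,2,3\}$. Condition on the edges outside $T$, on the number of neighbours in $T$ of each $w\notin T$, and on the number $m$ of edges inside $T$.

Encode the remaining randomness by a matrix with three rows. It has a column $(x_{1w},x_{2w},x_{3w})$ for each $w\notin T$, and one extra column $(1-x_{23},1-x_{13},1-x_{12})$. The column sums are fixed by the conditioning, and each row sum equals $d+1-m$. Every matrix with these margins comes from exactly one graph. The trade at $T\setminus\{i\}$ is the resampling given row $i$. We are thus in the setting of Section 3, with $\Lambda=\sum_{e\subset T}L_e$.

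The ordered pairs of distinct $e,e'\subset T$ contribute $\langle f,(\Lambda^2-\Lambda)f\rangle$ to $\Sigma_1$. Whether $T$ is exceptional is determined by the conditioning. So Lemma \ref{lem:three} gives
\[
\Sigma_1\ge\frac16\sum_e\E\big[N_e\,(L_ef)^2\big],
\]
where $N_e(x)$ is the number of $t\notin e$ such that $e\cup\{t\}$ is not exceptional at $x$. Since $L_ef(x)=0$ when $h_e(x)=0$, it remains to show that $N_e\ge n/2-20$ whenever $h_e\ge1$. Write $e=\{u,v\}$.

Suppose $d\ge4$. If $e\cup\{t\}$ is exceptional, rows $u$ and $t$ differ in at most four columns. Then $h_{\{u,t\}}\le2$, and $|N(u)\cap N(t)|\ge d-3$ by \eqref{eq:codeg}. Since
\begin{equation}\label{eq:paths}
\sum_{t\ne u}|N(u)\cap N(t)|=d(d-1),
\end{equation}
there are at most $d(d-1)/(d-3)\le d+8$ such $t$. Hence $N_e\ge n/2-10$.

Suppose $d\le3$. All but at most $20$ vertices $t$ are at distance at least $3$ from both $u$ and $v$. For such $t$ one has $a=d+2h_e$ and $b=d-h_e$. So $a\ne b$, and the triple is not exceptional.
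\end{proof}

\subsection{Disjoint pairs}
\begin{lem}\label{lem:disjoint}
$\Sigma_0\ge-2\,\D(f)$.
\end{lem}

\begin{proof}
Let $e=\{u,v\}$ and $e'=\{w,z\}$ be disjoint. Call \emph{block} the $2\times2$ array of entries between $e$ and $e'$. Let $M$ be the event that the block is a perfect matching, and set
\[
Z_{e,e'}=\E\big[\1_M\,\E[L_ef\,|\,\F_e,M]^2\big].
\]
We first show that
\begin{equation}\label{eq:cross}
\langle L_ef,L_{e'}f\rangle\ge-\tfrac12(Z_{e,e'}+Z_{e',e}).
\end{equation}

Condition on the following data: the entries $x_{uv}$ and $x_{wz}$; the edges disjoint from $e\cup e'$; the sums $x_{uy}+x_{vy}$ and $x_{wy}+x_{zy}$ for $y\notin e\cup e'$; and the number of edges in the block. These data are measurable for both $\F_e$ and $\F_{e'}$. We work on one of the resulting fibres.

A permutation of $\Delta_e\setminus e'$ acts on the fibre by permuting the attachments of these vertices to $u$ and $v$. Let $\Pi$ be the average over these permutations, and define $\Pi'$ in the same way from $\Delta_{e'}\setminus e$. The projections $\Pi$ and $\Pi'$ commute with each other and with $P_e$ and $P_{e'}$. Moreover $P_e\Pi=P_e$ and $P_{e'}\Pi'=P_{e'}$.

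Thus $L_e$ is the identity on the range of $I-\Pi$, and $L_{e'}$ is the identity on the range of $\Pi(I-\Pi')$. These two subspaces contribute non-negatively to $\langle L_ef,L_{e'}f\rangle$. Hence
\[
\langle L_ef,L_{e'}f\rangle\ge\langle L_eg,L_{e'}g\rangle,\qquad g=\Pi\Pi'f .
\]
By the degree constraints, two graphs of the fibre with the same block lie in the same orbit. So $g$, $P_eg$ and $P_{e'}g$ are functions of the block.

If the block has $0$ or $4$ edges, $g$ is constant. If it has $1$ or $3$ edges, then on functions of the block $P_e$ averages over the exchange of its rows and $P_{e'}$ over the exchange of its columns. These operations commute, so $\langle L_eg,L_{e'}g\rangle\ge0$.

Suppose the block has two edges. If they meet at a vertex of $e'$, the trade at $e$ does not change the block, and $L_eg=0$. If they meet at a vertex of $e$, then $L_{e'}g=0$. So only $M$ contributes. On $M$ both $P_eg$ and $P_{e'}g$ are constant, because a trade can turn one matching into the other. Therefore
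\begin{align*}
\E[L_eg\,L_{e'}g\,|M]&=\var(g|M)+\E[L_eg|M]\,\E[L_{e'}g|M]\\
&\ge-\tfrac12\big(\E[L_ef|M]^2+\E[L_{e'}f|M]^2\big),
\end{align*}
where we used that $\1_M$ is invariant under $\Pi\Pi'$. Averaging over the fibres and applying Jensen's inequality proves \eqref{eq:cross}.

It remains to show that $\sum_{e'}Z_{e,e'}\le2\|L_ef\|^2$ for each $e$. Condition on $\F_e$, and put $F=L_ef$, which then has mean zero. Put $N=2h_e$. For $y\in\Delta_e$, let $\sigma_y=1$ if $y\in N(u)$ and $\sigma_y=-1$ otherwise. The vector $\sigma$ is uniform among the sign vectors with sum zero.

The event $M$ is empty unless $e'\subset\Delta_e$. In that case $\1_M=(1-\sigma_w\sigma_z)/2$ and $\P(M)\ge1/2$, so
\[
\P(M)\,\E[F|M]^2\le\tfrac12\,\E[F\sigma_w\sigma_z]^2 .
\]
For distinct indices one has $\E\sigma_1\sigma_2=-\frac1{N-1}$ and $\E\sigma_1\sigma_2\sigma_3\sigma_4=\frac3{(N-1)(N-3)}$. Hence, in the covariance matrix of the variables $\sigma_w\sigma_z$, each row has absolute sum at most
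\[
1+\frac{2N(N-2)}{(N-1)^2}+\frac{N(N-2)}{(N-1)^2}\le4 .
\]
The three terms come from equal, overlapping and disjoint pairs. It follows that $\sum_{e'\subset\Delta_e}\E[F\sigma_w\sigma_z]^2\le4\,\E F^2$, as required.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:gap}]
By \eqref{eq:expand} and the last two lemmas,
\[
\|Lf\|^2\ge\Big(\frac n{12}-\frac{13}3\Big)\langle f,Lf\rangle .
\]
So every non-zero eigenvalue of $L$ is at least $n/24$ when $n\ge104$. Only finitely many pairs $(n,d)$ remain, and for each of them the kernel of $L$ consists of the constants.
\end{proof}

\section{Weak transport-entropy inequalities and concentration}

\subsection{The variance bound}
For $e=\{u,v\}$, $y\in\Delta_e\cap N(u)$ and $z\in\Delta_e\cap N(v)$, let $x^{e,y,z}$ be the graph in which $uy,vz$ are replaced by $uz,vy$. Set
\[
\Gamma(F)(x)=\frac1n\sum_{e:\,h_e\ge1}\frac1{2h_e}\sum_{y,z}\big(F(x)-F(x^{e,y,z})\big)_+^2 .
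\]
On the subsets of given size of an $N$-set, the dynamics that performs each transposition at unit rate has spectral gap $N$ \cite{DS87}. Applying this given $\F_e$, and then Theorem \ref{thm:gap}, we obtain
\begin{equation}\label{eq:Gamma}
\var F\le C_0\,\E\,\Gamma(F),\qquad F:\G\to\R .
\end{equation}

Let $\xi$ be a slope of $f$. Then
\[
\big(f(x)-f(x^{e,y,z})\big)_+^2\le4(\xi_{uy}^2+\xi_{vy}^2+\xi_{uz}^2+\xi_{vz}^2),
\]
and each vertex of $\Delta_e$ takes part in $h_e$ of these switches. Hence
\[
\Gamma(f)\le\frac2n\sum_{e=\{u,v\}}\ \sum_{w\in\Delta_e}(\xi_{uw}^2+\xi_{vw}^2).
\]
In this sum an edge of $x$ occurs at most $2(n-1-d)$ times, and a non-edge at most $2d$ times. Thus
\begin{equation}\label{eq:load}
\Gamma(f)\le4(1-p)\sum_{x_{ij}=1}\xi_{ij}^2+4p\sum_{x_{ij}=0}\xi_{ij}^2\le4|\xi|^2 .
\end{equation}
Together with \eqref{eq:Gamma}, this proves the first part of Theorem \ref{thm:ES}.

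\subsection{Exponential moments}
\begin{lem}\label{lem:exp}
There are $\eta_0,C_1>0$ such that, if $f$ has a slope with $|\xi|\le\eta_0$ on $\G$, then $\bar f=f-\E f$ satisfies
\[
\E\big[\bar f^2e^{|\bar f|}\big]\le C_1\,\E|\xi|^2 .
\]
\end{lem}

\begin{proof}
Assume that $0$ is a median of $f$ and that $\eta_0\le1/2$. Then $f$ changes by at most $1$ along a switch. Put $F=fe^{|f|/2}$. The mean value theorem gives $\Gamma(F)\le C(1+F^2)\Gamma(f)$. Since $0$ is also a median of $F$, \eqref{eq:Gamma} and \eqref{eq:load} yield
\[
\E F^2\le2\var F\le C'\,\E|\xi|^2+C'\eta_0^2\,\E F^2 .
\]
If $2C'\eta_0^2\le1$, we get $\E[f^2e^{|f|}]\le2C'\E|\xi|^2\le1$. In particular $(\E f)^2\le2C'\E|\xi|^2\le1$ and $\E e^{|f|}\le e+1$. We conclude with the inequality $\bar f^2e^{|\bar f|}\le2e\,(f^2+(\E f)^2)e^{|f|}$.
\end{proof}

Markov's inequality, applied to $\eta_0f$, now gives the second part of Theorem \ref{thm:ES}.

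\subsection{Duality}
Let $\theta:\R^E\to\R_+$ be convex, with $\theta(0)=0$ and at least linear growth. Define
\[
\Tb_\theta(\nu_1|\nu_2)=\inf_{X\sim\nu_2,\,Y\sim\nu_1}\E\,\theta(X-\E[Y|X]),\qquad Q_\theta\varphi(x)=\inf_y\{\varphi(y)+\theta(x-y)\}.
\]
We use the dual characterization of \cite[Section 4.2]{GRST}. It states that the inequality
\begin{equation}\label{eq:T}
\Tb_\theta(\nu_1|\nu_2)\le H(\nu_1|\mu)+H(\nu_2|\mu)\qquad\text{for all }\nu_1,\nu_2
\end{equation}
holds if and only if $\E e^{Q_\theta\varphi}\,\E e^{-\varphi}\le1$ for every $\varphi$ that is convex, Lipschitz and bounded from below.

\begin{proof}[Proof of Theorem \ref{thm:transport}]
Put $K=e(2C_1+e)$ and $\eta=\min(\eta_0,1/K)$, and define
\[
\vartheta(v)=\sup_{|\zeta|\le\eta}\{\zeta\cdot v-K|\zeta|^2\}.
\]
Let $\varphi$ be convex, Lipschitz and bounded from below. The function $g=Q_\vartheta\varphi$ has the same properties. If $\xi(x)$ is a subgradient of $g$ at $x$, then for all $v$,
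\[
g(x)+\xi(x)\cdot v\le g(x+v)\le\varphi(x)+\vartheta(v).
\]
Taking the supremum over $v$ shows that $|\xi|\le\eta$ and $\varphi\ge g+K|\xi|^2$. So Lemma \ref{lem:exp} applies to $g$.

Using $e^s\le1+s+\frac12s^2e^{|s|}$ with $s=\bar g$, we first get
\begin{equation}\label{eq:upper}
\log\E e^{Q_\vartheta\varphi}\le\E g+\tfrac12C_1\E|\xi|^2\le\E\varphi .
\end{equation}
Next take $s=-\bar g-K|\xi|^2$. Since $K\eta\le1$ and $e^{|\bar g|}\le e+\bar g^2e^{|\bar g|}$,
\[
\tfrac12\E[s^2e^{|s|}]\le e\,\E\big[(\bar g^2+K^2|\xi|^4)e^{|\bar g|}\big]\le e(2C_1+e)\,\E|\xi|^2=K\,\E|\xi|^2 .
\]
Hence $\E e^s\le1$, and therefore
\begin{equation}\label{eq:lower}
\log\E e^{-\varphi}\le-\E\,Q_\vartheta\varphi .
\end{equation}

Apply \eqref{eq:upper} to $Q_\vartheta\varphi$ in place of $\varphi$, and add \eqref{eq:lower}. Since $Q_\vartheta Q_\vartheta=Q_\theta$ with $\theta(v)=2\vartheta(v/2)$, we obtain \eqref{eq:T} for this $\theta$. Finally, $\theta(v)\ge c\min(|v|^2,|v|)$. For $\{0,1\}$-valued vectors, $|X_{ij}-\E[Y_{ij}|X]|=\P(X_{ij}\ne Y_{ij}|X)$, so that $|X-\E[Y|X]|=\rho$. The infimum over couplings is attained because $\G$ is finite.
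\end{proof}

\subsection{Dimension-free concentration}
Inequality \eqref{eq:T} tensorizes \cite[Section 4.3]{GRST}: the measure $\mu^k$ satisfies it with the cost $\sum_{i\le k}\theta(v_i)$. Following Marton, take for $\nu_1$ the measure $\mu^k$ conditioned on a set $A$, and for $\nu_2$ the measure $\mu^k$ conditioned on being far from $A$. This gives the following statement.

\begin{cor}
For all $n,d,k$, all non-empty $A\subset\G^k$ and all $t\ge0$,
\[
\mu^k(A)\ \mu^k\Big(x:\ \inf_{y\in\operatorname{conv}A}\sum_{i=1}^k\min(|x_i-y_i|^2,|x_i-y_i|)\ge t\Big)\le e^{-ct}.
\]
In particular, Talagrand's convex distance $d_T(x,A)=\operatorname{dist}(x,\operatorname{conv}A)$ on $\G$ satisfies $\mu(A)\,\mu(d_T(\cdot,A)\ge t)\le e^{-ct}$ for $t\ge1$.
\end{cor}

\section{The switch chain}

\begin{proof}[Proof of Theorem \ref{thm:switch}]
We start from \eqref{eq:Gamma}. Each switch arises from two pairs $e$. So the terms of $\E\,\Gamma(f)$ with $h_e\ge d/10$ are bounded by the right-hand side of \eqref{eq:switch}. So are all the terms if $d<60$. It remains to treat the pairs $e=\{u,v\}$ with $1\le h_e<d/10$, when $d\ge60$. We replace each switch $x\to x^{e,y,z}$ of this kind by a random path of four switches.

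\emph{The paths.} Choose $t\notin\{u,v,y,z\}$ with $|N(t)\cap N(u)|\le3d/4$. By \eqref{eq:paths} there are at least $n-\frac43d-4\ge n/4$ choices. Then choose
\[
r\in(N(u)\cap N(v))\setminus N[t],\qquad q\in N(t)\setminus(N[u]\cup N[v]).
\]
There are at least $d/4-h_e-3\ge d/10$ choices for each. The seven vertices $u,v,t,y,z,r,q$ are distinct. Consider the switches
\begin{align*}
\sigma_1&:\ uy,\,tq\to ty,\,uq, & \sigma_2&:\ ty,\,vr\to vy,\,tr,\\
\sigma_3&:\ vz,\,tr\to tz,\,vr, & \sigma_4&:\ tz,\,uq\to uz,\,tq .
\end{align*}
Perform $\sigma_1$ then $\sigma_2$ if $x_{ty}=0$, and $\sigma_2$ then $\sigma_1$ otherwise. Next perform $\sigma_3$ then $\sigma_4$ if $x_{tz}=0$, and $\sigma_4$ then $\sigma_3$ otherwise. Each step is a valid switch, and the final graph is $x^{e,y,z}$.

By the Cauchy--Schwarz inequality, $(f(x)-f(x^{e,y,z}))^2$ is at most four times the sum of the squared increments along the path. We average this bound over $(t,r,q)$. In $\Gamma(f)$, each step of each path then carries a weight at most
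\[
\frac{C}{n\,h_e(x)}\cdot\frac1{nd^2}.
\]

\emph{Congestion.} Fix a graph $x'$ and a switch at $x'$, and consider the paths that use it. Up to a bounded number of choices, we know which $\sigma_i$ it is, the values of $x_{ty}$ and $x_{tz}$, and the roles of its four vertices. This reveals $t$, one of $u,v$, one of $r,q$, and one of $y,z$. The three remaining vertices determine $x$, by undoing the previous steps. They are chosen as follows.
\begin{itemize}
\item The other vertex of $e$ can be chosen in at most $n$ ways.
\item The other one of $r,q$ is adjacent in $x'$ to $u$, $v$ or $t$, which leaves at most $3d$ choices.
\item The other one of $y,z$ belongs to $\Delta_e(x')$. Since $|\Delta_e(x')|\le2h_e(x)+4\le6h_e(x)$, the sum of $1/h_e(x)$ over its choices is at most $6$.
\end{itemize}
The total weight on the given switch is therefore at most $C\,nd/(n^2d^2)=C/(nd)$. As $\mu$ is uniform, this proves \eqref{eq:switch}.

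\emph{Conclusion.} The number of pairs of disjoint edges is the same for all graphs in $\G$, and is of order $(nd)^2$. So the switch chain performs each switch with the same probability, of order $(nd)^{-2}$. It holds with probability at least $1/3$, so its eigenvalues are at least $-1/3$. Hence \eqref{eq:switch} bounds the relaxation time by $Cnd$.

For the lower bound take $f(x)=x_{12}$. Its variance is $p(1-p)\ge p/2$. An edge is removed by at most $nd$ switches, so the integral in \eqref{eq:switch} is at most $2p\,nd$. The relaxation time is thus at least $c\,nd$. Finally, $|\G|\le n^{nd}$, which gives the bound on the mixing time.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AP23} R. Adamczak and B. Polaczyk, \emph{Concentration inequalities for some negatively dependent binary random variables}, ALEA 20 (2023).

\bibitem{AS19} R. Adamczak and M. Strzelecki, \emph{On the convex Poincar\'e inequality and weak transportation inequalities}, Bernoulli 25 (2019).

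\bibitem{BL97} S. Bobkov and M. Ledoux, \emph{Poincar\'e's inequalities and Talagrand's concentration phenomenon for the exponential distribution}, Probab. Theory Related Fields 107 (1997).

\bibitem{Cap08} P. Caputo, \emph{On the spectral gap of the Kac walk and other binary collision processes}, ALEA 4 (2008).

\bibitem{CCL03} E. Carlen, M. Carvalho and M. Loss, \emph{Determination of the spectral gap for Kac's master equation and related stochastic evolution}, Acta Math. 191 (2003).

\bibitem{CBS18} C. J. Carstens, A. Berger and G. Strona, \emph{A unifying framework for fast randomization of ecological networks with fixed (node) degrees}, MethodsX 5 (2018).

\bibitem{CGJ18} N. Cook, L. Goldstein and T. Johnson, \emph{Size biased couplings and the spectral gap for random regular graphs}, Ann. Probab. 46 (2018).

\bibitem{CDG07} C. Cooper, M. Dyer and C. Greenhill, \emph{Sampling regular graphs and a peer-to-peer network}, Combin. Probab. Comput. 16 (2007); corrigendum (2012).

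\bibitem{DS87} P. Diaconis and M. Shahshahani, \emph{Time to reach stationarity in the Bernoulli--Laplace diffusion model}, SIAM J. Math. Anal. 18 (1987).

\bibitem{Erc26} E. Ercan, \emph{Lorentzian entropy, subgaussian matrix concentration, and sharp functional inequalities for all matroids}, arXiv:2611.00626.

\bibitem{FQW26} W. Fu, Q. Qin and G. Wang, \emph{Spectral gap for the binary fixed-margin swap chain}, preprint (2026). Cited from memory; no result of it is used here.

\bibitem{GRST} N. Gozlan, C. Roberto, P.-M. Samson and P. Tetali, \emph{Kantorovich duality for general transport costs and applications}, J. Funct. Anal. 273 (2017).

\bibitem{KTV99} R. Kannan, P. Tetali and S. Vempala, \emph{Simple Markov-chain algorithms for generating bipartite graphs and tournaments}, Random Structures Algorithms 14 (1999).

\bibitem{Mar96} K. Marton, \emph{A measure concentration inequality for contracting Markov chains}, Geom. Funct. Anal. 6 (1996).

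\bibitem{Sam00} P.-M. Samson, \emph{Concentration of measure inequalities for Markov chains and $\Phi$-mixing processes}, Ann. Probab. 28 (2000).

\bibitem{Sam17} P.-M. Samson, \emph{Transport-entropy inequalities on locally acting groups of permutations}, Electron. J. Probab. 22 (2017).

\bibitem{Tal95} M. Talagrand, \emph{Concentration of measure and isoperimetric inequalities in product spaces}, Publ. Math. IH\'ES 81 (1995).

\bibitem{Tay81} R. Taylor, \emph{Constrained switchings in graphs}, Combinatorial Mathematics VIII, Lecture Notes in Math. 884 (1981).

\bibitem{TY23} K. Tikhomirov and P. Youssef, \emph{Sharp Poincar\'e and log-Sobolev inequalities for the switch chain on regular bipartite graphs}, Probab. Theory Related Fields 185 (2023).

\bibitem{Wor99} N. Wormald, \emph{Models of random regular graphs}, Surveys in Combinatorics (1999).

\end{thebibliography}

\end{document}
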